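# Strong noetherianity of regular graded algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every noetherian connected graded algebra that is Auslander regular and Cohen–Macaulay is strongly noetherian. We also prove that every noetherian Artin–Schelter regular algebra of global dimension four, generated in degree one, is Auslander regular and Cohen–Macaulay, and hence strongly noetherian. Both results hold over any field and use no classification. It follows that the Hilbert schemes of these algebras are projective, and that naïve blowups never occur among their factor rings.

## 1. Introduction

Let $k$ be a field and $R=k\oplus R_1\oplus R_2\oplus\cdots$ a connected graded $k$-algebra. "Noetherian" means left and right noetherian. The algebra $R$ is *strongly noetherian* if $R_C=R\otimes_kC$ is noetherian for every commutative noetherian $k$-algebra $C$.

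This condition, introduced by Artin, Small and Zhang [ASZ], underlies moduli theory in noncommutative projective geometry. It makes Hilbert schemes projective [AZ2]. It also ensures that the point modules determine a factor ring that is essentially a twisted homogeneous coordinate ring [RZ1].

The condition is not automatic: naïve blowups are noetherian but not strongly noetherian [Ro1, KRS, RSt]. Nevins and Sierra [NS] therefore studied algebras that are only assumed noetherian. Their point space is an inverse limit of projective schemes, and under geometric hypotheses their canonical birationally commutative factor is a naïve blowup in large degree.

Can this behaviour occur for the regular algebras for which the method of point modules was invented [ATV1]? We show that the standard homological hypotheses exclude it in every dimension, and that those hypotheses are automatic in dimension four.

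### Results

The algebra $R$ is *Artin–Schelter (AS) regular* of dimension $g$ if it has global dimension $g$ and finite Gelfand–Kirillov (GK) dimension, and $\operatorname{Ext}^j_R(k,R)$ is zero for $j\ne g$ and one-dimensional for $j=g$.

For a finitely generated graded left or right module $M$, put $j(M)=\inf\{j:\operatorname{Ext}^j_R(M,R)\neq0\}$. A noetherian $R$ is:

- *Auslander–Gorenstein* if it has finite injective dimension on both sides, and $j(N)\ge j$ for all $M$, all $j$ and all graded submodules $N\subseteq\operatorname{Ext}^j_R(M,R)$;
- *Auslander regular* if it is Auslander–Gorenstein of finite global dimension;
- *Cohen–Macaulay* if $j(M)+\operatorname{GKdim}M=\operatorname{GKdim}R<\infty$ for all $M\neq0$.

By the usual filtration arguments, being Auslander–Gorenstein and Cohen–Macaulay in this graded sense is equivalent to the ungraded version [Bj, Ek, Le].

**Theorem A.** *Every noetherian connected graded algebra that is Auslander regular and Cohen–Macaulay is strongly noetherian.*

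*"Auslander regular" may be weakened to "Auslander–Gorenstein" if the Hilbert series of all finitely generated graded modules have a common denominator $(1-t^a)^b$.*

**Theorem B.** *Every noetherian AS regular algebra of dimension four that is generated in degree one is Auslander regular, Cohen–Macaulay and strongly noetherian.*

*Generators of arbitrary degrees are allowed if the algebra is a domain of GK dimension four.*

**Corollary C.** *Let $R$ be a graded factor ring of an algebra as in Theorem A or B.*

1. *The graded quotients of a fixed finitely generated graded module, with a fixed Hilbert function, are parametrized by a projective scheme.*
2. *Suppose that $k$ is algebraically closed and $R$ is generated in degree one. Then the point space of $R$ is a projective scheme $X$. The canonical birationally commutative factor of $R$ agrees in large degree with a twisted homogeneous coordinate ring $B(X,\mathcal L,\sigma)$, with $\mathcal L$ $\sigma$-ample.*
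3. *No graded homomorphism from $R$ to a naïve blowup algebra of* [KRS, RSt] *with nonempty centre of blowup is surjective in large degree.*

### What was known

In dimension at most three, the properties in Theorem B follow from the classification [ATV1, ATV2, Le, ASZ]. In higher dimension they were known in the presence of extra structure, such as a polynomial identity or enough normal elements [StaZ, Zh, ASZ].

In dimension four, Artin, Tate and Van den Bergh proved that noetherian regular algebras are domains [ATV2, Theorem 3.9]. The three properties in Theorem B have since been verified family by family, for example in [LPWZ, ZZ, SZL]. Using classification results, Rogalski and Zhang obtained them for the algebras that have a proper $\mathbb Z^2$-grading [RZ2]. See [Ro2] for a survey.

To my knowledge, none of the three properties was known for all noetherian regular algebras of dimension four, and the implication in Theorem A was not known.

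We do not prove that AS regular algebras are noetherian. In dimension at least five, the Auslander and Cohen–Macaulay conditions remain hypotheses.

### Method

The main step toward Theorem A is Theorem 4.3: in a family of modules, the GK dimension of the fibre cannot jump on a Zariski dense set. If it did, forms of degree $\delta$ on an $m$-dimensional base would cut out on the order of $\delta^m$ jumping points. A Bézout inequality, modelled on the intersection algorithm of Stückrad and Vogel [SV], allows only $O(\delta^{m-1})$. Duality then turns this dimension bound into generic flatness. A link between fibre dimension and flatness over central subalgebras appears earlier in work of Brown [Br].

For Theorem B we use the double Ext spectral sequence and the multiplicity identities of [ATV2], together with two new ingredients, Lemmas 6.2 and 6.3.

## 2. Dimension and duality

Unless stated otherwise, a *module* over a graded noetherian ring is a finitely generated graded left or right module, and submodules are graded. We write $M(n)_i=M_{n+i}$ and $H_M(t)=\sum_n(\dim_kM_n)t^n$. Degree shifts are suppressed when they play no role. Recall that an $\mathbb N$-graded ring is right noetherian if its graded right ideals are finitely generated.

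Let $R$ be noetherian and connected graded. Put
$$E^jM=\operatorname{Ext}^j_R(M,R),\qquad D=\mathbf R\operatorname{Hom}_R(-,R).$$
Suppose that $R$ has finite graded injective dimension on both sides. Then $D$ is a duality between the bounded derived categories of right and left modules, with $DDX\cong X$. There is a spectral sequence
$$E^p(H^qX)\ \Longrightarrow\ H^{p-q}(DX),\tag{2.1}$$
whose differentials go from $(p,q)$ to $(p+s,q+s-1)$ for $s\ge2$.

Consider the following condition.

**(G1)** There are $a,b\ge1$ such that $(1-t^a)^bH_M(t)\in\mathbb Z[t^{\pm1}]$ for every module $M$.

It holds if $R$ has finite global dimension. Indeed, a finite free resolution gives $H_M=q_MH_R$ with $q_M\in\mathbb Z[t^{\pm1}]$. In particular $H_R=1/q_k$, and the roots of $q_k$ are roots of unity [SteZ, §2].

Assume (G1). For large $n$, the function $\dim_kM_n$ is a polynomial on each residue class modulo $a$. The GK dimension $d(M)$, which we call the *dimension* of $M$, is the order of the pole of $H_M$ at $t=1$. If $d(M)>0$, the largest degree of these polynomials is $d(M)-1$. We put $d(0)=-\infty$.

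For $r\ge\max(d(M),0)$ set
$$e_r(M)=\lim_{t\to1}(1-t)^rH_M(t).$$
This is additive on exact sequences, and it is positive exactly when $d(M)=r$. In that case we call it the *multiplicity* $e(M)$. By (G1),
$$e_r(M)\in\varepsilon\,\mathbb Z_{\ge0},\qquad\text{where }\varepsilon=a^{-b}.\tag{2.2}$$

If $f$ is central and homogeneous of degree $\delta>0$, then $d(M)\le d(M/fM)+1$. If $f$ also acts injectively on $M\ne0$, then equality holds and $e(M/fM)=\delta e(M)$.

A nonzero module is *pure* if all its nonzero submodules have the same dimension.

**Definition.** A noetherian connected graded algebra is *good of dimension $g$* if it satisfies (G1) and, for every module $M$:

**(G2)** $E^jM=0$ for $j<g-d(M)$;

**(G3)** $d(E^jM)\le g-j$ for all $j$.

By (G3), $E^j=0$ for $j>g$, so the duality above is available. Conditions (G2) and (G3) together give
$$d(E^jM)\le d(M)\quad\text{for all }j.\tag{2.3}$$

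**Lemma 2.1.** *Assume* (G1). *Then $R$ is good if and only if it is Auslander–Gorenstein and Cohen–Macaulay.*

*Proof.* With $g=d(R)$, the Cohen–Macaulay condition gives (G2), and the Auslander condition then gives (G3).

Conversely, let $R$ be good and $M\neq 0$. By (G2), $j(M)\ge g-d(M)$. By (2.1), $M$ has a finite filtration whose factors are subquotients of the modules $E^pE^pM$ with $p\ge j(M)$. Hence $d(M)\le g-j(M)$ by (G3). So $j(M)+d(M)=g$, and taking $M=R$ gives $g=d(R)$. The Auslander condition now follows from (G3). ∎

**Lemma 2.2.** *If $R$ is good of dimension $g$, then $R[y]$, with $\deg y=1$, is good of dimension $g+1$.*

*Proof.* The ring $A=R[y]$ is noetherian. We check (G1)–(G3), with $b+1$ in place of $b$. These conditions on a module are preserved by extensions, so we may assume that $y$ acts on $M$ either as zero or injectively.

In the first case $E^j_AM\cong E^{j-1}_RM$, and the conditions follow.

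In the second case $H_M=H_{M/yM}/(1-t)$, and the long exact sequence gives
$$E^j_AM/yE^j_AM\ \hookrightarrow\ E^{j+1}_A(M/yM)\cong E^j_R(M/yM).$$
This gives (G3). It also gives (G2), by the graded Nakayama lemma. ∎

The next lemma is a form of the familiar bidual construction for pure modules; compare [Bj].

**Lemma 2.3.** *Let $R$ be good of dimension $g$ and let $M$ be pure of dimension $r$. Put $j=g-r$ and $M^+=E^jE^jM$.*

1. *There is a natural embedding $M\hookrightarrow M^+$ whose cokernel has dimension less than $r$.*
2. *Let $f$ be central and homogeneous of degree $\delta>0$, acting injectively on $M$. Then $M^+/fM^+$ is pure of dimension $r-1$ and multiplicity $\delta e(M)$.*

*Proof.* (1) By (G2) there is a triangle $(E^jM)[-j]\to DM\to Y$, where $Y=\tau_{>j}DM$. Dualizing gives an exact sequence
$$H^0(DY)\to M\to M^+\to H^1(DY).$$
The cohomology modules of $Y$ have dimension less than $r$, by (G3). So do those of $DY$, by (2.1) and (2.3). Since $M$ is pure, (1) follows.

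(2) We first claim that if $d(N)\le s$, then $E^{g-s}N$ has no nonzero submodule $L$ with $d(L)<s$. The complex $DN$ has no cohomology below degree $g-s$, so
$$\operatorname{Hom}(L,E^{g-s}N)=H^{g-s}\mathbf R\operatorname{Hom}(L,DN)\cong H^{g-s}\mathbf R\operatorname{Hom}(N,DL).$$
The last group is zero, because $DL$ has cohomology only in degrees greater than $g-s$. This proves the claim.

Now put $N=E^jM$, so that $d(N)\le r$. Since $E^j(M/fM)=0$, the element $f$ acts injectively on $N$. Hence $d(N/fN)\le r-1$, and there is an exact sequence
$$0\to M^+\xrightarrow{\ f\ }M^+\to E^{j+1}(N/fN).$$
By (1), $M^+/fM^+$ has dimension $r-1$ and multiplicity $\delta e(M)$. By the claim with $s=r-1$, it is pure. ∎

## 3. Extension of the base field

For algebraically closed $k$, the noetherian assertion below is known in general [ASZ, §5]. Discreteness of multiplicities gives it over any field.

**Proposition 3.1.** *If $R$ is good of dimension $g$ and $K/k$ is any field extension, then the $K$-algebra $R_K$ is good of dimension $g$, with the same $a$ and $b$.*

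*Proof.* For finitely generated extensions we also prove the following statement.

$(*)$ If an $R$-module $M$ has no nonzero submodule of dimension less than $r$, then neither does $M_K$.

Such an extension is a tower of finite and simple transcendental extensions, and in both cases $R_K$ is noetherian.

*Finite extensions.* Regarding an $R_K$-module $N$ as an $R$-module multiplies its Hilbert series by $[K:k]$. Since $\operatorname{Hom}_k(K,k)\cong K$, we have $E^j_{R_K}N\cong E^j_RN$ as $R$-modules. Conditions (G1)–(G3) follow. Statement $(*)$ holds because $M_K$ is a finite direct sum of copies of $M$.

*The extension $K=k(y)$.* Let $B=R\otimes k[y]$, with $y$ in degree zero. Write a given $R_K$-module as $N=L\otimes_{k[y]}K$ for a $B$-module $L$.

The $k[y]$-torsion submodule of any $B$-module is finitely generated, so one nonzero polynomial kills it. Given $j$, we can therefore choose an irreducible $\pi\in k[y]$ acting injectively on $L$, on $\operatorname{Ext}^j_B(L,B)$ and on $\operatorname{Ext}^{j+1}_B(L,B)$. Put $k'=k[y]/(\pi)$. Over $k'$, the module $L/\pi L$ has the Hilbert series of $N$, and
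$$E^j_{R_{k'}}(L/\pi L)\cong\operatorname{Ext}^j_B(L,B)\otimes_{k[y]}k'$$
has the Hilbert series of $E^j_{R_K}N$. Thus (G1)–(G3) follow from the finite case.

For $(*)$, let $N\subseteq M_K$ and take $L=N\cap M[y]$. Then $L/yL$ embeds in $M$ and has the Hilbert series of $N$.

*Arbitrary extensions.* A finitely presented graded $R_K$-module, together with any finitely generated submodule, is defined over a finitely generated extension of $k$. So the submodule and the quotient are finitely presented, and (G1) holds for all such modules.

We show by induction on $r$ that a finitely presented $M$ with $d(M)\le r$ satisfies the ascending chain condition. This is clear for $r=0$. Let $N_1\subseteq N_2\subseteq\cdots$ be finitely generated submodules of $M$. By (2.2), the bounded nondecreasing sequence $e_r(N_i)$ is constant for $i\ge i_0$, say.

Write $M/N_{i_0}=M'\otimes_{K'}K$ with $K'/k$ finitely generated. Let $T\subseteq M'$ be the largest submodule of dimension less than $r$. For $i\ge i_0$, the image of $N_i/N_{i_0}$ in $(M'/T)\otimes_{K'}K$ has dimension less than $r$. It is defined over a finitely generated extension of $K'$, so it is zero by $(*)$. Thus the modules $N_i/N_{i_0}$ lie in $T\otimes_{K'}K$, and the chain stabilizes by induction.

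Hence $R_K$ is noetherian. Every $R_K$-module is now defined over a finitely generated extension, and (G2) and (G3) follow by flat base change. ∎

## 4. The dimension of fibres

In this section $k$ is algebraically closed and $R$ is good of dimension $g$. Let $C=k[x_1,\dots,x_m]$ with $m\ge1$, placed in degree zero, and let $K$ be its fraction field.

A *family* is a finitely generated graded $R_C$-module $M$. Its generic fibre is the $R_K$-module $M_K=M\otimes_CK$. Its fibre at $\xi\in k^m$ is the $R$-module $M|_\xi=M\otimes_Ck(\xi)$, where $k(\xi)=C/\mathfrak m_\xi$.

**Lemma 4.1.** *For an exact sequence of families $0\to M'\to M\to M''\to0$,*
$$d(M|_\xi)=\max\{d(M'|_\xi),\,d(M''|_\xi)\}.$$
*Moreover, $d(\operatorname{Tor}^C_i(M,k(\xi)))\le d(M|_\xi)$ for all $i$.*

*Proof.* By right exactness, the first assertion reduces to $d(M'|_\xi)\le d(M|_\xi)$. Put $\mathfrak m=\mathfrak m_\xi$. The Rees ring $R\otimes_k\bigoplus_s\mathfrak m^s$ is noetherian by Hilbert's basis theorem. So the Artin–Rees argument gives $M'\cap\mathfrak m^sM\subseteq\mathfrak mM'$ for some $s$.

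Thus $M'|_\xi$ is a subquotient of $M/\mathfrak m^sM$. The latter has a finite filtration whose factors are quotients of finite sums of copies of $M|_\xi$. This proves the inequality.

Each $\operatorname{Tor}^C_i(M,k(\xi))$ is a subquotient of a finite sum of copies of $M$, and it equals its own fibre at $\xi$. So the second assertion follows from the first. ∎

We now homogenize. Put $S=k[y_0,\dots,y_m]$ and $A=R\otimes S$, bigraded by degree in $R$ and degree in $y$. With the total grading, $A$ is good of dimension $g+m+1$, by Lemma 2.2. Dimensions and multiplicities of $A$-modules refer to the total grading. For the rest of this section, $\varepsilon$ is the constant of (2.2) for $A$.

For a bigraded $A$-module $N$, let $N^\circ$ be the part of $N[y_0^{-1}]$ of $y$-degree zero. It is a family, with $x_i=y_i/y_0$. The functor $N\mapsto N^\circ$ is exact. Every family $M$ arises in this way: take the $A$-submodule of $M[y_0^{\pm1}]$ generated by a finite set of homogeneous generators of $M$. A bigraded free resolution shows that
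$$(E^j_AN)^\circ\cong\operatorname{Ext}^j_{R_C}(N^\circ,R_C).\tag{4.1}$$

We write $N|_\xi$ for $N^\circ|_\xi$. Then
$$d(N|_\xi)\le d(N)-1.\tag{4.2}$$
Indeed, $N|_\xi$ is finitely generated over $R$. So the image of the natural map $N\to N|_\xi\otimes k[y_0^{\pm1}]$ contains $N|_\xi\otimes y_0^sk[y_0]$ for large $s$.

**Proposition 4.2 (Bézout inequality).** *Let $N$ be a pure bigraded $A$-module of dimension $r$. Let $\Gamma\subset k^m$ be a finite set that is the common zero set of polynomials of degree at most $\delta$, where $\delta\geq 1$. If $d(N|_\xi)\ge r-m$ for every $\xi\in\Gamma$, then*
$$|\Gamma|\le m\,\delta^{m-1}e(N)/\varepsilon.$$

*Proof.* Homogenize the given polynomials to degree $\delta$. Let $V\subseteq S_\delta$ be their span, and put $J=VS$. We construct bigraded modules $N_0=N,N_1,\dots,N_m$ such that each $N_i$ is either zero, or pure with
$$d(N_i)=r-i,\qquad e(N_i)\le\delta^ie(N).\tag{4.3}$$

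Given $N_i$, let $T_i$ be the submodule of elements killed by a power of $J$, and put $N_i'=N_i/T_i$. If $N_i'=0$, put $N_{i+1}=0$.

Otherwise choose $s$ with $J^sT_i=0$. Multiplication by generators of $J^s$ embeds $N'_i$ in a finite sum of shifts of $N_i$. So $N_i'$ is pure of dimension $r-i$, and as a quotient of $N_i$ it satisfies $e(N_i')\le e(N_i)$.

The $S$-module $N_i'$ has only finitely many associated primes. To see this, take an ideal $\mathfrak q\subset S$ maximal among annihilators of nonzero elements. It is prime, and the elements it kills form a nonzero $A$-submodule that is torsion-free over $S/\mathfrak q$. Repeating this in the quotient gives a filtration, which is finite because $A$ is noetherian.

No associated prime contains $V$, since no nonzero element of $N_i'$ is killed by $J$. As $k$ is infinite, some $f_i\in V$ lies in none of them, and hence acts injectively on $N_i'$. Put
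$$N_{i+1}=(N_i')^+/f_i(N'_i)^+.$$
Lemma 2.3 gives (4.3) for $N_{i+1}$. This completes the construction.

Let $\Gamma_i=\{\xi\in\Gamma:T_i|_\xi\ne0\}$. If $\xi\in\Gamma\setminus\Gamma_i$, then $N_i|_\xi=N_i'|_\xi$. When this fibre is nonzero, Lemma 4.1 and the vanishing of $f_i$ at $\xi$ give
$$d(N_i|_\xi)\le d\big((N_i')^+|_\xi\big)=d(N_{i+1}|_\xi).$$
So a point of $\Gamma$ outside $\Gamma_0\cup\dots\cup\Gamma_{m-1}$ would satisfy $d(N_m|_\xi)\ge r-m$. This contradicts (4.2) and (4.3). Therefore
$$\Gamma=\Gamma_0\cup\dots\cup\Gamma_{m-1}.$$

It remains to bound $|\Gamma_i|$, and we may assume $N_i\neq0$. The family $T_i^\circ$ is killed by a power of the ideal of $\Gamma$. By the Chinese remainder theorem, $T_i[y_0^{-1}]=T_i^\circ[y_0^{\pm1}]$ is a direct sum of $|\Gamma_i|$ nonzero bigraded summands. The image of $T_i$ in $T_i[y_0^{-1}]$ meets each summand nontrivially. For large $s$, this image is isomorphic to $y_0^sT_i\subseteq N_i$.

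Hence $N_i$ contains a direct sum of $|\Gamma_i|$ nonzero submodules. By purity and (2.2), each has dimension $r-i$ and multiplicity at least $\varepsilon$. Thus
$$\varepsilon|\Gamma_i|\le e(N_i)\le\delta^ie(N).$$
Summing over $0\le i\le m-1$ proves the proposition. ∎

**Theorem 4.3.** *For every family $M$, the set*
$$\Sigma=\{\xi\in k^m: d(M|_\xi)>d(M_K)\}$$
*is not Zariski dense.*

*Proof.* Write $M=N^\circ$. For each $i$, the largest submodule of $N$ of dimension at most $i$ is stable under the $k^\times$-action defined by the $y$-degree, so it is bigraded. These submodules give a finite filtration of $N$ whose nonzero factors are pure. By Lemma 4.1 we may assume that $N$ is pure, say of dimension $r$.

If $M_K=0$, then a nonzero element of $C$ kills $M$, and the assertion is clear. Suppose that $M_K\ne0$, and put $j=g+m+1-r$. By Lemma 2.3 and (4.1), $M_K$ embeds in $E^j_{R_K}E^j_{R_K}M_K$. In particular $E^j_{R_K}M_K\ne0$. Since $R_K$ is good, (G2) gives $j\ge g-d(M_K)$. Therefore every $\xi\in\Sigma$ satisfies
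$$d(N|_\xi)\ge d(M_K)+1\ge r-m.$$

Suppose that $\Sigma$ is dense, and let $\delta\ge1$. Evaluations at points of $\Sigma$ span the dual of the space $C_{<\delta}$ of polynomials of degree less than $\delta$. So we can choose $\Gamma\subseteq\Sigma$ for which evaluation $C_{<\delta}\to k^\Gamma$ is bijective.

This $\Gamma$ is cut out by polynomials of degree at most $\delta$. Indeed, let $\ell_\xi\in C_{<\delta}$ take the value $1$ at $\xi$ and $0$ at the other points of $\Gamma$. Then $\sum_\xi\ell_\xi=1$. Given $\eta\notin\Gamma$, choose $\xi$ with $\ell_\xi(\eta)\ne0$, and multiply $\ell_\xi$ by a linear polynomial vanishing at $\xi$ but not at $\eta$. The product vanishes on $\Gamma$ but not at $\eta$.

Proposition 4.2 now gives
$$\binom{\delta-1+m}{m}\le m\,\delta^{m-1}e(N)/\varepsilon,$$
which is false for large $\delta$. ∎

## 5. Generic flatness and the proof of Theorem A

The field $k$ is again arbitrary.

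**Theorem 5.1.** *Let $R$ be good, let $C$ be a finitely generated commutative $k$-domain, and let $M$ be a finitely generated graded $R_C$-module. Then $M_f$ is flat over $C_f$ for some nonzero $f\in C$.*

*Proof.* *Case 1: $k$ is algebraically closed and $C=k[x_1,\dots,x_m]$.* We may assume $m\ge1$. Let $g$ be the dimension of $R$, and put $\mathcal E^j=\operatorname{Ext}^j_{R_C}(M,R_C)$. By (4.1), these families vanish for $j>g+m+1$.

Their generic fibres are the modules $E^j_{R_K}M_K$, which have dimension at most $g-j$ by Proposition 3.1. By Theorem 4.3 and Lemma 4.1, there is a nonzero $f\in C$ such that
$$d\big(\operatorname{Tor}^C_i(\mathcal E^j,k(\xi))\big)\le g-j\qquad\text{for all }i,j,\text{ whenever }f(\xi)\neq0.\tag{5.1}$$

Fix such a $\xi$. Let $F\to M$ be a resolution by finitely generated graded free $R_C$-modules, and put $X=F\otimes_Ck(\xi)$. Then $H^{-i}X=\operatorname{Tor}_i^C(M,k(\xi))$, so $X$ has bounded cohomology. Also
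$$DX=\operatorname{Hom}_{R_C}(F,R_C)\otimes_Ck(\xi).$$
Replacing $k(\xi)$ by its Koszul resolution shows that $H^q(DX)$ has a finite filtration whose factors are subquotients of the modules $\operatorname{Tor}_i^C(\mathcal E^{q+i},k(\xi))$ with $i\ge0$. By (5.1),
$$d(H^q(DX))\le g-q\quad\text{for all }q.$$

Condition (G2) therefore gives $E^p(H^q(DX))=0$ for $p<q$. By (2.1), $X\cong DDX$ has no cohomology in negative degrees. In particular $\operatorname{Tor}_1^C(M_n,k(\xi))=0$ for every $n$. Each $M_n$ is a finitely generated $C$-module, so it is locally free at $\xi$. Hence $M_f$ is flat.

*Case 2: $C$ is a polynomial ring over an arbitrary field.* By Proposition 3.1, Case 1 applies over $\bar k$. It gives a nonzero $\bar f\in C\otimes\bar k$. By integrality, $\bar f$ divides a nonzero $f\in C$. Then $M_f$ is flat by faithfully flat descent.

*Case 3: the general case.* Choose a Noether normalization $P\subseteq C$. By Case 2 and openness of the regular locus, there is a nonzero $f\in P$ such that $M_f$ is flat over $P_f$ and $C_f$ is regular. Each $(M_n)_f$ is then a maximal Cohen–Macaulay $C_f$-module or zero. By the Auslander–Buchsbaum formula it is projective over $C_f$. ∎

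Artin, Small and Zhang deduced generic flatness from strong noetherianity. We now argue in the opposite direction.

**Proof of Theorem A.** By Lemma 2.1, $R$ is good. Let $C$ be a commutative noetherian $k$-algebra. By symmetry it suffices to show that $R_C$ is right noetherian. By noetherian induction, assume that $R_{C/\mathfrak a}$ is right noetherian for every nonzero ideal $\mathfrak a$.

If $uv=0$ for nonzero $u,v\in C$, then $uR_C$ is a cyclic $R_{C/(v)}$-module and $R_C/uR_C=R_{C/(u)}$. So $R_C$ is right noetherian. We may therefore assume that $C$ is a domain, with fraction field $K$.

Let $I\subseteq R_C$ be a graded right ideal. Since $R_K$ is noetherian by Proposition 3.1, there is a finitely generated graded right ideal $I_0\subseteq I$ such that $I/I_0$ is $C$-torsion.

The module $M=R_C/I_0$ is defined over a finitely generated $k$-subalgebra of $C$. By Theorem 5.1 and base change, $M_f$ is flat over $C_f$ for some nonzero $f\in C$. Let $T$ be the $C$-torsion submodule of $M$. It contains $I/I_0$, and each of its elements is killed by a power of $f$. We must show that $T$ is noetherian.

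Since $M/T$ is torsion-free, $T/fT$ embeds in $M/fM$, which is noetherian by induction. Hence $T=T'+fT$ for some finitely generated graded $T'\subseteq T$. Each $T_n$ is a finitely generated $C$-module, so it is killed by a power of $f$. It follows that $T_n=T_n'$ for every $n$.

Thus $T$ is a finitely generated module over $R_{C/(f^s)}$ for some $s$, and it is noetherian by induction. So $I/I_0$, and hence $I$, is finitely generated. ∎

## 6. Global dimension four

Let $R$ be a noetherian AS regular algebra of dimension four, with $E^4k\cong k(l)$.

Suppose first that $R$ is generated in degree one. By the symmetry of the minimal resolution of $k$ [LPWZ, Lemma 1.1],
$$1/H_R(t)=1-nt+\sum_st^{n_s}-nt^{l-1}+t^l,\qquad 2\le n_s\le l-2,$$
and this polynomial is palindromic. Its order of vanishing at $1$, which is $d(R)$, is therefore even. The order is at most four by Descartes' rule of signs, and at least three by [LPWZ, Lemma 1.2]. So $d(R)=4$. A noetherian regular algebra of global dimension and GK dimension four is a domain [ATV2, Theorem 3.9].

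In both cases of Theorem B, then, $R$ is a domain with $d(R)=4$. We show that it is good. Condition (G1) holds, since the global dimension is finite. Fix an integer $\alpha\ge a$ such that $R$ is generated in degrees at most $\alpha$.

### Standard facts

Let $\mathfrak m=R_{\ge1}$. Local duality [Jø] gives
$$\dim_kH^i_{\mathfrak m}(M)_n=\dim_k(E^{4-i}M)_{-n-l}.\tag{6.1}$$
Here $H^0_{\mathfrak m}(M)$ is the largest submodule of $M$ of finite length. In particular, $E^4M$ always has finite length. If $M$ has finite length, then $E^jM=0$ for $j<4$.

Call $M$ *torsion* if $d(M)\le3$. For nonzero homogeneous $u\in R$ of positive degree, $R/uR$ has dimension three and multiplicity $(\deg u)\,e(R)$. So $M$ is torsion exactly when it vanishes on tensoring with the graded quotient division ring of $R$. Consequently:

- $E^0M=0$ if $M$ is torsion;
- $E^jM$ is torsion for all $M$ and all $j\ge1$;
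- every module has a free submodule with torsion quotient.

Dualizing a finite free resolution gives $\sum_j(-1)^jH_{E^jM}(t)=q_M(t^{-1})H_R(t)$. If $d(M)\le r$, then $(1-t)^{4-r}$ divides $q_M$. Comparing leading terms at $t=1$, we obtain for torsion $M$
$$e_3(M)=e_3(E^1M)-e_3(E^2M)+e_3(E^3M).\tag{6.2}$$
If $M$ and all the $E^jM$ have dimension at most two, we similarly obtain
$$e_2(M)=-e_2(E^1M)+e_2(E^2M)-e_2(E^3M).\tag{6.3}$$

**Lemma 6.1.** *Let $M$ be torsion.*

1. *$E^1E^3M=0$, and $E^2E^3M$ has finite length.*
2. *$d(E^1E^2M)\le\max\{0,\,d(E^3E^3M)\}$.*
3. *$E^2E^1M$ has finite length, and $E^3E^1M=E^4E^1M=0$.*
4. *If $E^1M=0$, then $E^3E^2M=E^4E^2M=0$.*

*Proof.* Apply (2.1) to $X=DM$. The term at $(p,q)$ is $E^pE^qM$, and nothing survives unless $p=q$. The terms with $p=0$ or $q=0$ vanish, as do those with $q=4$ and $p<4$. The terms with $p=4$ have finite length.

The positions $(1,3)$, $(3,1)$ and $(4,1)$ have no nonzero incoming or outgoing differentials. The same holds for $(3,2)$ and $(4,2)$ when $E^1M=0$.

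The positions $(2,3)$, $(2,1)$ and $(1,2)$ have no nonzero incoming differentials. Their outgoing differentials end, respectively, at $(4,4)$, at $(4,2)$, and at $(3,3)$ and $(4,4)$. All the assertions follow. ∎

### Two lemmas

**Lemma 6.2.** *If $d(N)\le1$ and $E^3N=E^4N=0$, then $N=0$.*

*Proof.* Suppose that $N$ is a nonzero right module with these properties. By (6.1) it does not have finite length. So its Hilbert function is bounded, and does not vanish in $\alpha$ consecutive large degrees.

Put $N^{(n)}=N_{\ge n}(n)$. The long exact sequence gives
$$E^3N^{(n)}\cong E^4\big((N/N_{\ge n})(n)\big).$$
Thus $E^3N^{(n)}$ has finite length, and by (6.1)
$$\dim_k(E^3N^{(n)})_{s-l}=\dim_kN_{n-s}\qquad(s\ge1).\tag{6.4}$$

We claim that the $N^{(n)}$, for large $n$, have only finitely many tables of graded Betti numbers. Let $P$ be the minimal free resolution of the left module $k$. Its finitely many generators lie in degrees between $0$ and some $l'$. Consider the complex $(N^{(n)}\otimes_RP)_s$, which computes $\operatorname{Tor}^R_*(N^{(n)},k)_s$.

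- For $s<0$ it is zero.
- For $s\ge l'$ it equals $(N\otimes_RP)_{n+s}$, which is exact once $n$ is large.
- For $0\le s<l'$ its dimension is bounded independently of $n$.

This proves the claim. So for $n$ in some infinite set $\Omega\subseteq\mathbb N$, the minimal resolutions $\partial_n$ of the $N^{(n)}$ have the same graded free terms $F_4,\dots,F_0$.

Let $\mathcal V$ be the set of all complexes with these terms and with differentials of degree zero. It lies in a finite-dimensional $k$-vector space, so it is a noetherian space in the Zariski topology. For each $s$, the function
$$h_s(\partial)=\dim_kH^3\big(\operatorname{Hom}_R(\partial,R)\big)_{s-l}$$
is upper semicontinuous on $\mathcal V$. Hence the sets
$$Z_s=\{\partial\in\mathcal V: h_s(\partial)+\dots+h_{s+\alpha-1}(\partial)>0\}\qquad(s\ge1)$$
are closed.

By (6.4), each $Z_s$ contains $\partial_n$ for all but finitely many $n\in\Omega$. Since $\mathcal V$ is noetherian, $\bigcap_sZ_s$ is the intersection of finitely many of the $Z_s$. It therefore contains some $\partial_n$. For this $n$, the module $E^3N^{(n)}$ is nonzero in infinitely many degrees, a contradiction. ∎

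**Lemma 6.3.** *If $M$ is pure of dimension three, then $d(E^3M)\le2$.*

*Proof.* Say $M$ is a right module. Let $\widehat M=\varinjlim_n\operatorname{Hom}_R(R_{\ge n},M)$ be its saturation [AZ1], which need not be finitely generated. There is an exact sequence
$$0\to M\to\widehat M\to H^1_{\mathfrak m}(M)\to0,$$
and no nonzero element of $\widehat M$ is killed by any $R_{\ge n}$. In particular, every nonzero submodule of $\widehat M$ meets $M$ nontrivially.

By (6.1), the graded pieces of $\widehat M$ are finite-dimensional. Put $c=\max_{0\le i<\alpha}\dim_k\widehat M_i$. For large $n$ let $W=\widehat M_{-n}$. Since $E^3M$ is torsion,
$$\dim_kW=\dim_k(E^3M)_{n-l}=O(n^2).$$
It suffices to improve this bound to $O(n)$.

For some $0\le i<\alpha$, the dimension of $R_{n+i}$ is at least a fixed positive multiple of $n^3$. For large $n$, the multiplication map $R_{n+i}\to\operatorname{Hom}_k(W,\widehat M_i)$ therefore has a nonzero kernel. So there is a nonzero homogeneous $u\in R$ with $Wu=0$ and $n\le\deg u<n+\alpha$.

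Define subspaces $W=W_0\supsetneq W_1\supsetneq\dots\supsetneq W_\rho=0$ as follows. The right ideal $R_{\ge n}$ is generated in degrees $n,\dots,n+\alpha-1$. So if $W_{s-1}\neq0$, there is a homogeneous $b_s$ in one of these degrees with $W_{s-1}b_s\ne0$. Put
$$W_s=\{w\in W_{s-1}:wb_s=0\}.$$
Each step lowers the vector space dimension by at most $c$, so $\dim_kW\le c\rho$.

Let $I_s$ be the right annihilator of $W_s$. Since $b_s\in I_s\setminus I_{s-1}$, we have a chain of graded right ideals
$$uR\subseteq I_0\subsetneq I_1\subsetneq\dots\subsetneq I_\rho=R.$$
Each $I_s/I_{s-1}$ embeds in a finite sum of shifts of $\widehat M$. As $M$ is pure, $I_s/I_{s-1}$ has dimension three, and so multiplicity at least $\varepsilon$ by (2.2). Therefore
$$\rho\,\varepsilon\le e(R/uR)\le(n+\alpha)\,e(R).$$
Hence $\dim_kW=O(n)$. ∎

### Proof of Theorem B

Each step is proved for left and right modules at once.

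*Step 1. If $T$ is torsion and $d(E^1T)\le2$, then $d(T)\le2$.*

Suppose not. Let $M$ be the quotient of $T$ by its largest submodule of dimension at most two. Then $M$ is pure of dimension three, and $E^1M$ embeds in $E^1T$. Lemma 6.3 and (6.2) give $e_3(M)=-e_3(E^2M)\le0$, a contradiction.

*Step 2. If $M$ is torsion, then $d(E^3M)\le1$.*

By Lemma 6.1(1) and Step 1, $d(E^3M)\le2$ for every torsion $M$. Put $T=E^3M$. Then $T$ and $E^3T$ have dimension at most two, $E^1T=0$, and $E^2T$ has finite length. By (6.3), $e_2(T)=-e_2(E^3T)\le0$. Thus $d(T)\le1$.

*Step 3. If $M$ is torsion, then $d(E^2M)\le2$.*

Lemma 6.1(2) and Step 2 give $d(E^1E^2M)\le1$. Now apply Step 1 to $E^2M$.

Factoring out a free submodule does not change $E^j$ for $j\ge2$, so Steps 2 and 3 hold for all modules. Since $E^1M$ is torsion and $E^4M$ has finite length, (G3) holds with $g=4$.

*Step 4. If $d(M)\le2$, then $E^1M=0$.*

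Put $N=E^1M$. By (6.2) and (G3), $d(N)\le2$. For the same reason $d(E^1N)\le2$. By Lemma 6.1(3), $E^2N$ has finite length and $E^3N=E^4N=0$. So (6.3) gives $e_2(N)=-e_2(E^1N)\le0$, and $d(N)\le1$. By Lemma 6.2, $N=0$.

*Step 5. If $d(M)\le1$, then $E^2M=0$.*

Put $N=E^2M$. By Step 4, (G3) and (6.3), $e_2(N)=e_2(M)=0$. So $d(N)\le1$. By Lemma 6.1(4), $E^3N=E^4N=0$. By Lemma 6.2, $N=0$.

The remaining cases of (G2) are among the standard facts above. Hence $R$ is good of dimension four. It is Auslander regular and Cohen–Macaulay by Lemma 2.1, and strongly noetherian by Theorem A. ∎

### Proof of Corollary C

Strong noetherianity passes to factor rings, so $R$ is strongly noetherian. For strongly noetherian algebras, part (1) is [AZ2, Theorem E4.3], and part (2) is [AZ2, Corollary E4.5] together with [RZ1, Theorem 1.1] and [NS, §4].

For (3), the image of such a homomorphism would be a strongly noetherian subalgebra of finite codimension. The naïve blowup would then be strongly noetherian, contrary to [KRS, Theorem 1.1] and [RSt, Theorem 1.1]. ∎
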